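\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bS{\mathbb{S}}
\newcommand\bF{\mathbb{F}}
\newcommand\bL{\mathbb{L}}
\newcommand\bM{\mathbb{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Fatou sets for fully nonlinear equations]
{On the least dimension of Fatou sets for fully nonlinear uniformly elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how small the set of nontangential convergence of a bounded solution of $F(D^2u)=0$ in a half-space of $\bR^d$ can be. Let $\delta(d,K)$ be the least Hausdorff dimension of this set over all operators with ellipticity ratio at most $K$. We prove that $\delta(d,K)=K^{O(1)}\exp(-\pi\sqrt K/2)$ as $K\to\infty$, and that $d-1-\delta(d,K)$ has exact order $(K-1)^2$ as $K\downarrow1$. The least dimension is attained by a smooth operator. It equals the least dimension of a set charged by a limit of elliptic measures of linear operators with the same ellipticity.
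\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the boundary behavior of bounded solutions of
\begin{equation}\label{eq}
F(D^2u)=0
\end{equation}
in $\bR^d_+=\{z=(x,y):x\in\bR^{d-1},\,y>0\}$, $d\ge2$. Solutions are continuous and are understood in the viscosity sense. We identify $\partial\bR^d_+$ with $\bR^{d-1}$. The \emph{Fatou set} $\Phi(u)$ consists of the points $x_0$ such that $u$ has a limit at $(x_0,0)$ within every cone $|x-x_0|\le Ay$.

For a bounded harmonic function this set has full Lebesgue measure. By contrast, our results give, for every $\gamma>0$, a smooth uniformly elliptic $F$ and a solution that oscillates between $0$ and $1$ along all vertical rays outside a set of Hausdorff dimension less than $\gamma$. The least ellipticity ratio for which this can happen is asymptotic to $(2/\pi)^2\log^2(1/\gamma)$ as $\gamma\downarrow0$.

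Fix $K>1$. Let $\bS$ be the space of symmetric $d\times d$ matrices, and put
$$
\bS_K=\{a\in\bS:I\le a\le KI\},\qquad P(M)=\max_{a\in\bS_K}\tr(aM).
$$
Denote by $\bF_K$ the class of functions $F$ on $\bS$ such that
$$
F(0)=0,\qquad F(M)-F(M')\le P(M-M')\quad\text{for all }M,M'\in\bS .
$$
A smooth function vanishing at the origin is in $\bF_K$ if and only if its gradient takes values in $\bS_K$. With $\dim$ standing for Hausdorff dimension, set
$$
\delta(d,K)=\inf\{\dim\Phi(u):F\in\bF_K,\ u\text{ is a bounded solution of \eqref{eq}}\}.
$$
Our first result describes this quantity at both ends of the range of $K$.

\begin{theorem}\label{thm:size}
There is a constant $N$, depending only on $d$, such that

\textup{(i)} for every $K>1$,
$$
\tfrac1{100}K^{-1/2}e^{-\pi\sqrt K/2}\le\delta(d,K)\le NK^{(d+1)/2}e^{-\pi\sqrt K/2};
$$

\textup{(ii)} for $1<K\le2$,
$$
\tfrac1{6000}(K-1)^2\le d-1-\delta(d,K)\le N(K-1)^2 .
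$$
\end{theorem}

Since $\delta$ is nonincreasing in $K$, we have $\delta(d,K)<d-1$ for all $K>1$. The infimum is attained, and it does not change if only vertical limits are asked for.

\begin{theorem}\label{thm:attain}
For every $K>1$ there exist $F\in\bF_K\cap C^\infty(\bS)$, a solution $u$ of \eqref{eq} with $0\le u\le1$, and a Borel set $E\subset\bR^{d-1}$ with $\dim E=\delta(d,K)$, such that
\begin{equation}\label{osc}
\liminf_{y\downarrow0}u(x,y)=0,\qquad\limsup_{y\downarrow0}u(x,y)=1\qquad\text{for all }x\notin E .
\end{equation}
\end{theorem}

The third result identifies $\delta$ with a quantity from the linear theory. Let $\bL_K$ be the set of operators $L=a^{ij}(z)D_{ij}$, where $a:\bR^d\to\bS_K$ is smooth with bounded derivatives. Let $\omega_L^z$ be the elliptic measure of $L$ in $\bR^d_+$ with pole $z$. Put $e=(0,1)\in\bR^d_+$, and let $\bM_K$ be the set of weak limits of sequences $\omega^e_{L_j}$ with $L_j\in\bL_K$.

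\begin{theorem}\label{thm:measure}
\textup{(i)} For every $F\in\bF_K$ and every bounded solution $u$ of \eqref{eq} there is $\omega\in\bM_K$, positive on every ball, such that $\omega$-almost every point is in $\Phi(u)$.

\textup{(ii)} No measure in $\bM_K$ charges a Borel set of dimension less than $\delta(d,K)$. Some measure in $\bM_K$ is concentrated on a set of dimension $\delta(d,K)$.

In particular, $\dim(\Phi(u)\cap B')\ge\delta(d,K)$ for every ball $B'\subset\bR^{d-1}$.
\end{theorem}

\begin{remark}
For $d=2$ the solution in Theorem \ref{thm:attain} is infinitely differentiable, by Nirenberg's theorem. For $d\ge3$ we only assert that it is a viscosity solution. The operator we construct is not positively homogeneous, and we do not determine the least dimension within the subclass of homogeneous operators. We also do not find the exact power of $K$ in Theorem \ref{thm:size}\,(i).
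\end{remark}

Fatou sets of nonlinear equations were first studied for the $p$-Laplacian. Wolff \cite{Wo} constructed bounded $p$-harmonic functions in the half-plane, $p>2$, whose Fatou sets have measure zero. Lewis \cite{Le} treated $1<p<2$, and Akman, Lewis, and Vogel \cite{ALV} considered higher dimensions and more general equations of $p$-Laplace type.

In the positive direction, Manfredi and Weitsman \cite{MW} and Fabes, Garofalo, Mar\'in-Malave, and Salsa \cite{FGMS} bounded the dimension of the Fatou set from below by a positive constant. They regard the solution as a solution of a linear equation in nondivergence form and use the properties of its elliptic measure, due to Bauman \cite{Ba}. The paper \cite{FGMS} is the closest earlier work. Its method applies to classical solutions of \eqref{eq} and gives a positive lower bound that depends on $d$ and $K$ in an unspecified way.

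It has long been known that the elliptic measure of a linear nondivergence operator may be singular \cite{MMS}. That does not show that the bound of \cite{FGMS} is of the right kind. The coefficients in such examples vary with the point, whereas \eqref{eq} is invariant under translations. Moreover, a solution of \eqref{eq} satisfies many linear equations and converges almost everywhere with respect to each of their elliptic measures. We know of no published upper bound for $\delta(d,K)$ other than $d-1$. Theorems \ref{thm:attain} and \ref{thm:measure} show that the linear argument, carried out with the best constants, loses nothing.

Several ideas used below come from earlier work. We modify the boundary data on ever finer scales without disturbing the solution away from the boundary, as Wolff does. Small sets of large nonlinear harmonic measure appear in Llorente, Manfredi, and Wu \cite{LMW}. The cut-off $\max(F,P-C)$ is taken from Krylov \cite{Kr12,Kr17}, and we use it twice. In Section \ref{sec:measure} it provides strong solutions approximating a viscosity solution. In Section \ref{sec:constr} we apply it infinitely often, alternately from above and from below, so that $F$ imitates the two Pucci operators on alternating ranges of $|D^2u|$. Homogeneous barriers for Pucci operators in cones go back to Miller \cite{Mi}; see also \cite{ASS}. The quadratic order in Theorem \ref{thm:size}\,(ii) is in line with the quadratic Carleson conditions of \cite{FKP,Ri}.

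In Section \ref{sec:aux} we define an exponent $\delta_*$ in terms of the single operator $P$. Sections \ref{sec:small} and \ref{sec:constr} produce a solution whose exceptional set has dimension at most $\delta_*$. In Section \ref{sec:measure} we show that $\delta=\delta_*$ and prove Theorems \ref{thm:attain} and \ref{thm:measure}. The two parts of Theorem \ref{thm:size} are proved in Sections \ref{sec:large} and \ref{sec:near}. The appendix collects the known facts about elliptic measures that we need.

\section{The Dirichlet problem and admissible exponents}\label{sec:aux}

Let $B'_r(x_0)$ be the open ball in $\bR^{d-1}$, let $B_r(x_0)$ be the open ball in $\bR^d$ centered at $(x_0,0)$, and let $B_r^+(x_0)$ be its upper half. Unless stated otherwise, $N$ denotes constants depending only on $d$ and $K$.

We use the standard theory of \eqref{eq} in bounded domains \cite{CC,CIL}: comparison, solvability, stability under locally uniform convergence of solutions and operators, the Harnack inequality, H\"older estimates, and the local maximum principle. For the convex operator $P$ we also use the Evans--Krylov theorem.

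Suppose that $v\le1$ is continuous in $B_r^+(x_0)\cup B'_r(x_0)$, that $P(D^2v)\ge0$, and that $v\le0$ on $B'_r(x_0)$. The usual exterior ball barrier gives
\begin{equation}\label{decay}
v(x,y)\le Ny/r\quad\text{in }B^+_{r/2}(x_0).
\end{equation}
The difference of a subsolution and a supersolution of \eqref{eq} is a subsolution of an extremal equation \cite[Theorem 5.3]{CC}. Letting $r\to\infty$ in \eqref{decay}, we therefore obtain the comparison principle for bounded functions in a half-space.

Hence, for $F\in\bF_K$ and bounded uniformly continuous $g$, equation \eqref{eq} has a unique bounded solution $S_Fg$ with boundary values $g$. It is the limit of solutions in expanding domains, and for all $r>0$
\begin{equation}\label{modulus}
|S_Fg(x,y)-g(x)|\le\osc_{B'_r(x)}g+Nyr^{-1}\osc_{\bR^{d-1}}g .
\end{equation}
If $F_j\to F$ locally uniformly in $\bF_K$, then $S_{F_j}g\to S_Fg$ locally uniformly, by compactness, \eqref{modulus}, and uniqueness.

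We write $S=S_P$. The functions $Sg$ are of class $C^2$ in $\bR^d_+$. The map $S$ commutes with translations and dilations, and
$$
S(g_1+g_2)\le Sg_1+Sg_2,\qquad S(\lambda g+c)=\lambda Sg+c\quad(\lambda\ge0).
$$

For $E\subset\bR^{d-1}$ and $s>0$, let $|E|_s$ be the infimum of $\sum r_i^s$ over countable covers of $E$ by open balls of radii $r_i$. If $|E|_s<1$ and $t>s$, then $|E|_t\le|E|_s$.

\begin{definition}
A number $s>0$ is \emph{admissible} if there is $c>0$ with the following property. For every $\varepsilon>0$ there is a continuous compactly supported function $g$ such that
$$
0\le g\le1,\qquad|\supp g|_s\le\varepsilon,\qquad Sg(e)\ge c .
$$
The infimum of the admissible numbers is denoted by $\delta_*$.
\end{definition}

Every $s>d-1$ is admissible, and so is every $s>\delta_*$. By the Harnack inequality, $e$ can be replaced in the definition by points that stay in a fixed compact subset of $\bR^d_+$.

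\section{Boundary data with small support}\label{sec:small}

Let $\mathcal C$ be the set of continuous $\bZ^{d-1}$-periodic functions on $\bR^{d-1}$ with values in $[0,1]$. For a periodic set $E$ put
$$
\|E\|_s=\inf\{|A|_s:E\subset A+\bZ^{d-1}\}.
$$
This quantity is subadditive in $E$.

The first lemma says that an operator which is within a constant of $P$ responds to rapidly oscillating data at least as favorably as $P$ does.

\begin{lemma}\label{lem:freeze}
Let $G\in\bF_K$ satisfy $G\ge P-C$ for a constant $C\ge0$. Let $g_0,g_1\in\mathcal C$, $g_0\le g_1$, $q\in[0,1]$, and $\eta\in(0,1)$. There is $\tau_0>0$ such that, if $0<\tau\le\tau_0$, $\varphi\in\mathcal C$, and $S\varphi\ge q$ for $y=\tau$, then
$$
S_G\big((1-\varphi)g_0+\varphi g_1\big)\ge S_G\big((1-q)g_0+qg_1\big)-4\eta\quad\text{for }y\ge\tau .
$$
\end{lemma}

\begin{proof}
Denote the left-hand side by $U$, and put $g_q=(1-q)g_0+qg_1$. Choose $\rho>0$ so that $g_0$ and $g_1$ oscillate by at most $\eta$ on balls of radius $\rho$. Put $A=C/2+K(d-1)\rho^{-2}$, and choose $T>0$ with $AT^2\le\eta$. By \eqref{modulus} there is $\tau_0\le\eta T$ such that $S_Gg_q(x,y)\le g_q(x)+\eta$ for $y\le\tau_0$.

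Fix $x_0$ and set $w=S\varphi$. In the cylinder $B'_\rho(x_0)\times(0,T)$ consider
$$
v=(1-w)g_0(x_0)+wg_1(x_0)-\eta-\frac{|x-x_0|^2}{\rho^2}-\frac yT-Ay(T-y).
$$
Since $P(D^2w)=0$ and $g_1(x_0)\ge g_0(x_0)$, we have
$$
P(D^2v)\ge2A-2K(d-1)\rho^{-2}=C,
$$
and so $G(D^2v)\ge0$. On the top and the lateral boundary of the cylinder, $v\le0\le U$. On the bottom, $v\le U$ by the choice of $\rho$. Therefore
$$
U(x_0,\tau)\ge v(x_0,\tau)\ge g_q(x_0)-3\eta\ge S_Gg_q(x_0,\tau)-4\eta .
$$
As $x_0$ is arbitrary, comparison in $\{y>\tau\}$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:boost}
Let $s$ be admissible and $q\in(0,1)$. Then for all $\varepsilon,\tau>0$ there is $\varphi\in\mathcal C$ with
\begin{equation}\label{boost}
\|\supp\varphi\|_s\le\varepsilon,\qquad S\varphi\ge q\quad\text{for }y\ge\tau .
\end{equation}
\end{lemma}

\begin{proof}
Call $q$ good if the assertion holds for it, and let $q^*$ be the supremum of the good numbers.

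First we find one good number. Take an integer $m\ge1/\tau$ and a function $g$ as in the definition of admissibility, with $m^{d-1-s}|\supp g|_s\le\varepsilon$. Put
$$
\varphi(x)=\max_{k\in\bZ^{d-1}}g(mx-k).
$$
Then $\varphi\in\mathcal C$ and $\|\supp\varphi\|_s\le\varepsilon$. Also $S\varphi(k/m,1/m)\ge Sg(e)\ge c$ for all $k$. By the Harnack inequality $S\varphi\ge c_1$ for $y=1/m$, where $c_1\in(0,1)$ depends only on $c,d,K$. By comparison the same holds for $y\ge1/m$. Thus $c_1$ is good.

Now let $q$ be good, and let $\varphi$ satisfy \eqref{boost}. Apply Lemma \ref{lem:freeze} with $G=P$, $g_0=\varphi$, $g_1=1$, and $c_1$ in place of $q$. Choose $\varphi_1\in\mathcal C$ with $\|\supp\varphi_1\|_s\le\varepsilon$ and $S\varphi_1\ge c_1$ for $y\ge\min(\tau,\tau_0)$. The function $\varphi'=(1-\varphi_1)\varphi+\varphi_1$ satisfies $\|\supp\varphi'\|_s\le2\varepsilon$, and for $y\ge\tau$
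$$
S\varphi'\ge(1-c_1)S\varphi+c_1-4\eta\ge(1-c_1)q+c_1-4\eta .
$$
Since $\varepsilon,\tau,\eta$ are arbitrary, $q^*\ge(1-c_1)q^*+c_1$. Hence $q^*=1$.
\end{proof}

\begin{lemma}\label{lem:erase}
Let $s$ be admissible, let $G\in\bF_K$ satisfy $G\ge P-C$, and let $g\in\mathcal C$. For all $\varepsilon\in(0,1)$ and $t>0$ there is $\varphi\in\mathcal C$ such that
$$
\|\supp\varphi\|_s\le\varepsilon,\qquad|S_G(\varphi g)-S_Gg|\le\varepsilon\quad\text{for }y\ge t .
$$
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:freeze} with $g_0=0$, $g_1=g$, $q=1-\varepsilon/2$, and $\eta=\varepsilon/8$. Take $\varphi$ from Lemma \ref{lem:boost} with $\tau=\min(t,\tau_0)$. Then for $y\ge t$
$$
S_Gg\ge S_G(\varphi g)\ge S_G(qg)-\varepsilon/2\ge S_Gg-\varepsilon .\qedhere
$$
\end{proof}

\section{Construction of an extremal solution}\label{sec:constr}

\begin{theorem}\label{thm:constr}
There exist $F\in\bF_K\cap C^\infty(\bS)$, a solution $u$ of \eqref{eq} with $0\le u\le1$, and a Borel set $E$ with $\dim E\le\delta_*$, such that \eqref{osc} holds.
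\end{theorem}

\begin{proof}
Let $Q$ be a mollification of $P$ with an even nonnegative kernel. Then $Q$ is smooth, its gradient takes values in $\bS_K$, and $Q\ge P$ by convexity. Take a smooth even convex function $\chi$ with $\chi(t)=|t|$ for $|t|\ge1$. For $G\in\bF_K\cap C^\infty$ define the smoothed cut-off
$$
G^C=\tfrac12\big[G+Q-C+\chi(G-Q+C)\big].
$$
Its gradient is a convex combination of those of $G$ and $Q$, and $G^C\ge P-C$. On any given bounded set, $G^C=G$ for large $C$. In particular, $G^C\in\bF_K\cap C^\infty$ for large $C$.

We also use the involution $G^*(M)=-G(-M)$ of $\bF_K$. It satisfies $S_{G^*}(1-g)=1-S_Gg$.

We construct $F_k\in\bF_K\cap C^\infty$, $g_k\in\mathcal C$, and $u_k=S_{F_k}g_k$ by induction, starting with $F_0(M)=\tr M$, $g_0=1/2$, and $t_0=1$. Let $k\ge1$, and put $s_k=\delta_*+1/k$. Using \eqref{modulus}, choose $t_k\in(0,\min(t_{k-1},1/k)]$ so that
\begin{equation}\label{tk}
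|u_{k-1}(x,t_k)-g_{k-1}(x)|\le2^{-k}\quad\text{for all }x .
\end{equation}
Put $\Pi_k=\{t_k\le y\le k\}$.

Suppose that $k$ is odd. Let $F_k=(F_{k-1})^C$, with $C$ so large that $F_k=F_{k-1}$ for $|M|\le k$ and
$$
|S_{F_k}g_{k-1}-u_{k-1}|\le2^{-k}\quad\text{on }\Pi_k .
$$
This is possible by stability, since the solutions are periodic in $x$. By Lemma \ref{lem:erase} there is $\varphi_k\in\mathcal C$ such that $\|\supp\varphi_k\|_{s_k}\le2^{-k}$ and the function $g_k=\varphi_kg_{k-1}$ satisfies
$$
|S_{F_k}g_k-S_{F_k}g_{k-1}|\le2^{-k}\quad\text{on }\Pi_k .
$$
If $k$ is even, we apply the same step to the pair $(F_{k-1}^*,1-g_{k-1})$ and call the result $(F_k^*,1-g_k)$.

In both cases $|u_k-u_{k-1}|\le2^{1-k}$ on $\Pi_k$. Outside $\supp\varphi_k$ we have $g_k=0$ for odd $k$, and $g_k=1$ for even $k$.

On each bounded set the sequence $F_k$ is eventually constant, so it converges to some $F\in\bF_K\cap C^\infty$. The sets $\Pi_k$ increase to $\bR^d_+$. Hence $u_k$ converges locally uniformly to a solution $u$ of \eqref{eq}, and $|u-u_{k-1}|\le2^{2-k}$ on $\Pi_k$. Together with \eqref{tk} this gives
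$$
|u(x,t_k)-g_{k-1}(x)|\le2^{3-k}\quad\text{for all }x .
$$
Thus \eqref{osc} holds with $E=\bigcap_j\bigcup_{k\ge j}\supp\varphi_k$.

Finally, let $s>\delta_*$. For large $k$ we have $\|\supp\varphi_k\|_s\le2^{-k}$. A ball of radius less than one has at most $N$ integer translates meeting a given unit cube. So the part of $E$ in any unit cube has $s$-content at most $N\sum_{k\ge j}2^{-k}$ for all large $j$. Hence $\dim E\le s$.
\end{proof}

\section{Proof of Theorems \ref{thm:attain} and \ref{thm:measure}}\label{sec:measure}

The argument here adapts that of \cite{FGMS} to viscosity solutions. To pass to linear equations without enlarging $K$, we use the following special case of \cite[Theorem 1.2]{Kr17}; see also \cite[Theorem 2.1]{Kr13}. In the notation of \cite{Kr17}, one takes $F=\bar F=P$ and $G=H-P$.

\begin{theorem}[Krylov]\label{thm:krylov}
Let $D$ be a bounded $C^2$ domain, $p>d$, and $h\in W^2_p(D)$. If $H\in\bF_K$ and $H-P$ is bounded, then there is $v\in W^2_p(D)$ with $H(D^2v)=0$ a.e.\ in $D$ and $v=h$ on $\partial D$.
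\end{theorem}

\begin{lemma}\label{lem:approx}
Let $F\in\bF_K$, and let $u$ be a solution of \eqref{eq} with $|u|\le1$. Put $f_j=u(\cdot,1/j)$. There are $L_j\in\bL_K$ such that
$$
u_j(z):=\int f_j\,d\omega^z_{L_j}\to u(z)\quad\text{for every }z\in\bR^d_+ .
$$
\end{lemma}

\begin{proof}
Put $u^j(x,y)=u(x,y+1/j)$. Take a smooth bounded domain $D$ with $B_j^+(0)\subset D\subset\bR^d_+$, and a smooth function $h$ with $|h-u^j|\le1/j$ on $\bar D$. For $C\ge0$, Theorem \ref{thm:krylov} applies to $H=\max(F,P-C)$. Its solution $v$ is also a viscosity solution \cite{Li}. As $C\to\infty$, it converges uniformly to the solution of \eqref{eq} in $D$ with data $h$. Fix $C$ so that $|v-u^j|\le2/j$.

Since $-P(-M)\le H(M)\le P(M)$, there is a measurable $\bS_K$-valued function $a$ with $\tr(aD^2v)=0$ a.e.\ in $D$. Extend $a$ by $I$ outside $D$ and mollify it. This gives operators $L\in\bL_K$ with $\|Lv\|_{L_d(D)}$ arbitrarily small. By the Aleksandrov estimate we can choose one of them, $L_j$, such that the solution of $L_jv_j=0$ in $D$ with data $h$ satisfies $|v_j-v|\le1/j$.

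Now $|u_j-v_j|\le5$ in $B_j^+(0)$, and $|u_j-v_j|\le1/j$ on $B'_j(0)$. By \eqref{decay}, $|u_j-u^j|\le(4+Ny)/j$ in $B^+_{j/2}(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}\,(i)]
We may assume that $|u|\le1$. Write $\omega_j^z=\omega^z_{L_j}$ and $\omega_j=\omega_j^e$. By Lemma \ref{lem:app}\,(i) these measures are tight. Passing to a subsequence, we may assume that, weakly,
$$
\omega_j\to\omega\in\bM_K,\qquad f_j\omega_j\to f\omega,
$$
where $f$ is Borel and $|f|\le1$. The same lemma and the Harnack inequality bound the $\omega_j$-measure of each ball from below, uniformly in $j$. Hence $\omega$ is positive on every ball.

Fix $z=(x,y)$, and let $k_j=d\omega_j^z/d\omega_j$. By the Harnack inequality, $|\log k_j|$ is bounded independently of $j$. By Lemma \ref{lem:app}\,(iii), the essential oscillation of $\log k_j$ on any ball of radius $r\le R/2$, where $R=\min(y,1)$, is at most $N(r/R)^\beta$. So the $k_j$ have equicontinuous versions. Let $k$ be a locally uniform limit of a subsequence. Then
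\begin{equation}\label{repr}
u(z)=\int kf\,d\omega,\qquad\int k\,d\omega=1 .
\end{equation}

By Besicovitch's differentiation theorem, $\omega$-almost every $x_0$ is a Lebesgue point of $f$ with respect to $\omega$. Fix such a point, a number $A>0$, and a number $T>2(A+1)$. Let $|x-x_0|\le Ay$ and $y\le1/(4T)$. Choose $r\in[Ty,2Ty]$ such that $B'=B'_r(x_0)$ has $\omega(\partial B')=0$.

The Harnack inequality gives $\omega^z_j\le N_T\,\omega_j^{(x_0,r)}$, where $N_T=N_T(d,K,T)$. Hence parts (ii) and (i) of Lemma \ref{lem:app} yield, in the limit,
$$
k\le\frac{NN_T}{\omega(B')}\quad\text{on }B',\qquad\int_{\bR^{d-1}\setminus B'}k\,d\omega\le\frac NT .
$$
By \eqref{repr},
$$
|u(z)-f(x_0)|\le\frac{NN_T}{\omega(B')}\int_{B'}|f-f(x_0)|\,d\omega+\frac{2N}T .
$$
Letting $y\to0$ and then $T\to\infty$, we see that $x_0\in\Phi(u)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:attain} and \ref{thm:measure}\,(ii)]
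Let $\omega\in\bM_K$. Solutions of $Lv=0$, $L\in\bL_K$, satisfy $P(D^2v)\ge0$. Therefore $\int g\,d\omega\le Sg(e)$ for continuous compactly supported $g$.

Suppose that $\omega$ charges a Borel set of dimension less than $s$. Then it charges a compact set $A$ with $|A|_s=0$. Cover $A$ by finitely many open balls with $\sum r_i^s\le\varepsilon$. Take $g$ supported in their union, with $0\le g\le1$ and $g=1$ on $A$. Then $Sg(e)\ge\omega(A)$, so $s$ is admissible. Thus no $\omega\in\bM_K$ charges a Borel set of dimension less than $\delta_*$.

Together with Theorem \ref{thm:measure}\,(i), this gives $\dim(\Phi(u)\cap B')\ge\delta_*$ for every bounded solution $u$ and every ball $B'$. For the solution in Theorem \ref{thm:constr} we have $\Phi(u)\subset E$ and $\dim E\le\delta_*$. Consequently
\begin{equation}\label{equal}
\delta(d,K)=\delta_*=\dim E,
\end{equation}
and the measure associated with this solution is concentrated on $E$.
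\end{proof}

\section{Proof of Theorem \ref{thm:size}\,(i)}\label{sec:large}

By \eqref{equal} it suffices to estimate $\delta_*$. In this section $N$ depends only on $d$.

Let $\rho=|z|$, and let $\theta\in[0,\pi/2]$ be the angle between $z$ and $e$. Take an orthonormal frame whose first two vectors point in the directions of increasing $\rho$ and $\theta$. For $f=f(\rho,\theta)$, the matrix $\rho^2D^2f$ is block diagonal in this frame. It consists of
\begin{equation}\label{frame}
\begin{pmatrix}\rho^2f_{\rho\rho}&\rho f_{\rho\theta}-f_\theta\\ \rho f_{\rho\theta}-f_\theta&f_{\theta\theta}+\rho f_\rho\end{pmatrix}
\quad\text{and}\quad(\rho f_\rho+f_\theta\cot\theta)I_{d-2}.
\end{equation}
The functions used below are $C^2$ across the axis $\theta=0$, so inequalities extend to the axis by continuity.

\begin{lemma}
We have $\delta_*\ge\frac1{100}K^{-1/2}e^{-\pi\sqrt K/2}$.
\end{lemma}

\begin{proof}
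Put
$$
\mu=\sqrt K+2,\qquad\sigma=\tfrac12e^{-\pi\mu/2},\qquad\alpha=\frac{\sigma\mu}{2K},\qquad\phi(\theta)=1-\sigma(\cosh\mu\theta-1).
$$
Then $1/2\le\phi\le1$ and $\alpha\sqrt K\le1$. We claim that $W=\rho^{-\alpha}\phi(\theta)$ satisfies $P(D^2W)\le0$.

Since $\phi'\le0$, the second block in \eqref{frame} is nonpositive. The first block is $\rho^{-\alpha}(M_1+M_2)$, where
$$
M_1=\begin{pmatrix}0&q\\q&r\end{pmatrix},\qquad
M_2=\begin{pmatrix}\alpha(\alpha+1)\phi&0\\0&-\sigma\mu\cosh\mu\theta-\alpha\phi\end{pmatrix},
$$
$$
q=(1+\alpha)\sigma\mu\sinh\mu\theta,\qquad r=-\sigma\mu(\mu-1)\cosh\mu\theta .
$$
We have $r\le-\sqrt K\,q$. The eigenvalues $\lambda_-<0\le\lambda_+$ of $M_1$ satisfy $|\lambda_-|\ge|r|$ and $\lambda_+|\lambda_-|=q^2$. Hence $K\lambda_+\le|\lambda_-|$, that is, $P(M_1)\le0$. Also $P(M_2)\le2K\alpha-\sigma\mu=0$. The claim follows by subadditivity.

Let $0\le g\le1$ be supported in a finite union of balls $B'_{r_i}(x_i)$. The function
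$$
\min\Big(1,\ 2\sum_ir_i^\alpha W(x-x_i,y)\Big)
$$
is a bounded continuous supersolution which majorizes $g$ on the boundary. Therefore $Sg(e)\le2\sum r_i^\alpha$, and $\alpha$ is not admissible. Finally, $\alpha\ge\frac14e^{-\pi}K^{-1/2}e^{-\pi\sqrt K/2}$ and $\frac14e^{-\pi}>\frac1{100}$.
\end{proof}

The barrier $W$ only measures the effect of a single small ball. For the upper bound we glue together many barriers with different poles, paying a fixed price for each change of pole. Put
$$
\kappa=\sqrt K-1/\sqrt K,\qquad\theta_1=\pi/2-1/\kappa .
$$
Since $\delta_*\le d-1$, we may assume that $K$ exceeds a large constant depending on $d$. In particular, $K\ge d+3$ and $\kappa\ge2$, so that $\theta_1\ge\pi/3$.

\begin{lemma}\label{lem:log}
There are a number $b$ with $0<b\le N\kappa^de^{-\pi\kappa/2}$ and an increasing convex function $\psi$, with $\psi(0)=0$ and $\psi(\theta_1)=2$, such that $w=-b\log\rho-\psi(\theta)$ is of class $C^2$ and satisfies $P(D^2w)\ge0$ in $\bR^d_+$.
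\end{lemma}

\begin{proof}
Define $\psi$ by $\psi(0)=0$ and
$$
\psi'(\theta)=b\,\theta^{2-d}e^{\kappa\theta}\int_0^\theta t^{d-2}e^{-\kappa t}\,dt=b\int_0^1\theta\, t^{d-2}e^{\kappa\theta(1-t)}\,dt .
$$
Then $\psi$ is smooth, increasing, and convex, $\psi'(0)=0$, and
\begin{equation}\label{ode}
\kappa\psi'-\psi''=(d-2)\psi'/\theta-b .
\end{equation}
Fix $b$ by the condition $\psi(\theta_1)=2$. On the interval $[\theta_1-1/\kappa,\theta_1]$ we have $\theta\ge1/\kappa$, and so $\psi'\ge N^{-1}b\kappa^{1-d}e^{\pi\kappa/2}$. This gives the bound for $b$.

For $w$ the blocks in \eqref{frame} are
$$
\begin{pmatrix}b&\psi'\\\psi'&-\psi''-b\end{pmatrix}\quad\text{and}\quad-(b+\psi'\cot\theta)I_{d-2}.
$$
In the same frame take $\nu=(K+1)^{-1/2}(\sqrt K,1,0,\dots,0)$ and $a=I+(K-1)\nu\otimes\nu\in\bS_K$. Then
$$
\rho^2\tr(aD^2w)=\frac{2K}{K+1}(\kappa\psi'-\psi'')+\frac{(K-1)^2}{K+1}\,b-(d-2)(b+\psi'\cot\theta).
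$$
By \eqref{ode} this equals
$$
(d-2)\psi'\Big[\frac{2K}{(K+1)\theta}-\cot\theta\Big]+b\Big[\frac{K^2-4K+1}{K+1}-(d-2)\Big].
$$
The first bracket is nonnegative because $\cot\theta\le1/\theta$. The second is at least $K-d-3\ge0$.
\end{proof}

\begin{lemma}
We have $\delta_*\le NK^{(d+1)/2}e^{-\pi\sqrt K/2}$.
\end{lemma}

\begin{proof}
Take $b,\psi,w$ from Lemma \ref{lem:log}, and let $\Gamma=\{\theta\le\theta_1\}$. Fix an integer $k\ge3$, and put
$$
\Sigma=\{2^{-k}\le y\le1\},\qquad\Lambda=bk\log2 .
$$
Then $w\le\Lambda$ in $\Sigma$. Let
$$
\mathcal V=\{2^{-j}v/(4d):0\le j\le k,\ v\in\bZ^{d-1},\ |v|\le8d\kappa\}.
$$
Let $T_m$ be the set of sums of at most $m$ elements of $\mathcal V$, with repetitions allowed, so that $T_0=\{0\}$. We regard these sums as boundary points. For $z\in\Sigma$ define
$$
U(z)=\frac1{2\Lambda}\max\Big(\{0\}\cup\big\{w(z-\xi)-m+\Lambda:\ m\ge0,\ \xi\in T_m,\ z-\xi\in\Gamma\big\}\Big).
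$$
Terms with $m\ge2\Lambda$ are nonpositive, so only finitely many terms matter. Also $0\le U\le1$.

\emph{Step 1: $U$ is a continuous subsolution.} Suppose that $z=(x,y)\in\Sigma$, $\xi\in T_m$, and $z-\xi\in\partial\Gamma$. Then $|x-\xi|=y\cot(1/\kappa)\le\kappa y$. Take $j$ with $2^{-j-1}<y\le2^{-j}$. The point of the lattice $2^{-j}(4d)^{-1}\bZ^{d-1}$ nearest to $x-\xi$ lies within $y/4$ of $x-\xi$, and it belongs to $\mathcal V$. Adding it to $\xi$, we get $\xi'\in T_{m+1}$ with $|x-\xi'|\le y/4$.

The angle $\theta'$ of $z-\xi'$ is less than $\pi/6\le\theta_1/2$. By convexity, $\psi(\theta')<1$. Since also $|z-\xi'|<|z-\xi|$, we obtain
$$
w(z-\xi')-(m+1)>w(z-\xi)-m .
$$
So near $z$ the term $(m,\xi)$ is smaller than a term which is present in a whole neighborhood of $z$. It follows that $U$ is locally the maximum of zero and finitely many $C^2$ subsolutions. Hence $U$ is continuous, and $P(D^2U)\ge0$ inside $\Sigma$.

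\emph{Step 2: the boundary data.} Put $g=U(\cdot,2^{-k})$ and $m=\lfloor2\Lambda\rfloor$. The support of $g$ lies in the union of the closed balls of radius $\kappa2^{-k}$ centered at the points of $T_m$. The inequality
$$
U(x,y)-y\le Sg(x,y-2^{-k})
$$
holds on $\partial\Sigma$ and for large $|x|$, hence in all of $\Sigma$. The term with $m=0$ shows that $U(0,1/4)\ge1/2$. Therefore $Sg(0,1/4-2^{-k})\ge1/4$, and $Sg(e)$ is bounded from below independently of $k$.

\emph{Step 3: counting.} Put $R=(17d\kappa)^{d-1}$. The number $n$ of elements of $\mathcal V$ is at most $(k+1)R$. The order of the summands is irrelevant, so for every $t\in(0,1)$
$$
\#T_m\le\binom{n+m}m\le t^{-m}(1-t)^{-n-1}.
$$
Taking $t=b/R\le1/2$, we get
$$
\log\#T_m\le2bk\log2\cdot\log(R/b)+2b(k+2).
$$
If $s>2b\log(R/b)+3b$, it follows that $\#T_m\cdot2^{-ks}\to0$ as $k\to\infty$. Thus every such $s$ is admissible.

The function $b\mapsto b\log(R/b)$ increases for small $b$. Hence Lemma \ref{lem:log} gives $\delta_*\le N\kappa^{d+1}e^{-\pi\kappa/2}$. It remains to note that $\sqrt K-1\le\kappa\le\sqrt K$.
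\end{proof}

\section{Proof of Theorem \ref{thm:size}\,(ii)}\label{sec:near}

Here $\varepsilon=K-1\in(0,1]$, and $N$ depends only on $d$.

\begin{lemma}
We have $\delta_*\le d-1-\varepsilon^2/6000$.
\end{lemma}

\begin{proof}
Take a continuous function $\chi$ supported in $[1,2]$, with $0\le\chi\le1$ and $\int t\chi(t)\,dt=1$. Put $\zeta(t)=\int_t^\infty(\tau-t)\chi(\tau)\,d\tau$. Then $\zeta\ge0$, $\zeta''=\chi$, $\zeta(0)=1$, and $\zeta(t)=0$ for $t\ge2$. With $n_j=16^j$, define
$$
h=\sum_{j=0}^{k-1}e^{-n_jy}\cos n_jx_1,\qquad V=h-\frac\varepsilon{16}\sum_{j=0}^{k-1}\zeta(n_jy).
$$
The matrix $D^2h$ has eigenvalues $\pm\lambda$ and zeros, where $\lambda=|\sum_jn_j^2e^{in_j(x_1+iy)}|$. Hence $P(D^2h)=\varepsilon\lambda$.

The intervals $1\le n_jy\le2$ are disjoint, and outside them $D^2V=D^2h$. On the $j$th interval,
$$
\lambda\ge n_j^2\Big(e^{-2}-\frac1{255}-\sum_{l\ge1}256^le^{-16^l}\Big)\ge\frac{n_j^2}8 ,
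$$
and so $P(D^2V)\ge\varepsilon\lambda-K\varepsilon n_j^2/16\ge0$. Thus $V$ is a subsolution in $\bR^d_+$.

Consequently $U=(V+\varepsilon k/32)^+/(2k)$ is a subsolution with values in $[0,1]$, and $U(0,2)\ge\varepsilon/64$. Let $g$ be $U(\cdot,0)$ multiplied by a cut-off function which equals one on $B'_R(0)$ and vanishes outside $B'_{2R}(0)$. By subadditivity and \eqref{decay}, there is $R$, independent of $k$, such that $Sg(0,2)\ge\varepsilon/128$.

On $\supp g$ we have $h(x,0)\ge\varepsilon k/32$. Divide $\bR^{d-1}$ into cubes of side $16^{-k}$. On every cube that meets $\supp g$ we have $h(x,0)\ge\varepsilon k/32-1$.

For $|c|\le1$, convexity gives $e^{tc}\le\cosh t+c\sinh t$. No nonempty sum of distinct $n_j$, taken with arbitrary signs, vanishes. So the mean of $e^{th(x,0)}$ over a period is at most $(\cosh t)^k\le e^{kt^2/2}$. Chebyshev's inequality with $t=\varepsilon/32$ shows that the number of cubes meeting $\supp g$ is at most
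$$
N(d,R)\,16^{k(d-1)}e^{-\varepsilon^2k/2048}.
$$
Let $k\to\infty$. Every $s>d-1-\varepsilon^2/(2048\log16)$ is admissible, and $2048\log16<6000$.
\end{proof}

\begin{lemma}
We have $\delta_*\ge d-1-N\varepsilon^2$.
\end{lemma}

\begin{proof}
We may assume that $\varepsilon$ is smaller than a constant depending on $d$. Let $0\le g\le1$ be continuous and supported in the union of $n$ balls $B'_r(x_i)$, $r\le1/8$. Put $u=Sg$. We first show that
\begin{equation}\label{L2}
u(e)^2\le N\gamma^{-1}nr^{d-1-\gamma},\qquad\gamma=N_0\varepsilon^2,
\end{equation}
for a suitable $N_0=N_0(d)$.

Let $p=d-1+1/(8d)$ and $W=y^{1/2}|z|^{-p}$. Then
$$
\Delta W=-\tfrac14y^{-3/2}|z|^{-p}+p(p+1-d)y^{1/2}|z|^{-p-2}\le-\tfrac18y^{-3/2}|z|^{-p},
$$
and $|D^2W|\le Ny^{-3/2}|z|^{-p}$. So $P(D^2W)\le0$ for small $\varepsilon$, and by comparison
\begin{equation}\label{upper}
u\le Nr^{p-1/2}\sum_iW(x-x_i,y+r).
\end{equation}
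Since $u\le1$, this gives
\begin{equation}\label{layer}
\int u^2(x,y)\,dx\le Nnr^{d-1}\quad\text{for }y\le2r .
\end{equation}

The equation $P(D^2u)=0$ implies $|\Delta u|\le N\varepsilon|D^2u|$. The Evans--Krylov theorem and the Harnack inequality give $y|Du|+y^2|D^2u|\le Nu$. Combining the Evans--Krylov theorem with the local maximum principle for $\pm(u-\mathrm{const})$ and Poincar\'e's inequality, we also get
\begin{equation}\label{EK}
y^2|D^2u(z)|^2\le Ny^{-d}\int_{|z'-z|<y/2}|Du(z')|^2\,dz' .
\end{equation}

For $\gamma\in(0,1/2]$ set $\Theta=nr^{d-1-\gamma}$ and
$$
X=\int_{y>2r}y^{-1-\gamma}u^2\,dz,\qquad Y=\int_{y>2r}y^{1-\gamma}|Du|^2\,dz .
$$
Let $\eta(y)=\eta_0(y/r)y^{1-\gamma}$, where $\eta_0\ge0$ is a fixed smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Then
$$
2\int\eta\,(|Du|^2+u\Delta u)\,dz=\int\eta''u^2\,dz .
$$
The integrals converge absolutely and there are no terms at infinity, by \eqref{upper}, the derivative bounds, and the inequality $2p>d$.

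By \eqref{layer}, the layer $r<y<2r$ contributes at most $N\Theta$ to each term. For $y>2r$ we have $\eta''=-\gamma(1-\gamma)y^{-1-\gamma}$. Furthermore, \eqref{EK} gives
$$
\int_{y>2r}y^{3-\gamma}|D^2u|^2\,dz\le N(Y+\Theta).
$$
Therefore, with constants independent of $\gamma$,
$$
2Y+\tfrac12\gamma X\le N\Theta+N\varepsilon X^{1/2}(Y+\Theta)^{1/2}\le N\Theta+Y+N_1\varepsilon^2X .
$$
Take $\gamma=4N_1\varepsilon^2$. Then $\gamma X\le N\Theta$. The Harnack inequality gives $u(e)^2\le NX$, and \eqref{L2} follows.

Now let $0<s<d-1-\gamma$. Let $g$, with $0\le g\le1$, be supported in a finite union of balls with $\sum r_i^s\le\sigma$, where $\sigma$ is small. Increase each radius to the nearest power $2^{-j}$, $j\ge3$. There are then at most $N\sigma2^{js}$ balls of radius $2^{-j}$. Split $g$ accordingly by a partition of unity. By subadditivity and \eqref{L2},
$$
Sg(e)\le N\gamma^{-1/2}\sigma^{1/2}\sum_j2^{-j(d-1-\gamma-s)/2}.
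$$
The right-hand side tends to zero with $\sigma$, so $s$ is not admissible.
\end{proof}

In view of \eqref{equal}, the proof of Theorem \ref{thm:size} is complete.

\section{Appendix}

Let $L\in\bL_K$. For bounded uniformly continuous $g$, the bounded solution of $Lv=0$ in $\bR^d_+$ with data $g$ is $\int g\,d\omega^z$, where $\omega^z=\omega_L^z$ is a probability measure. For a Borel set $E$, the function $z\mapsto\omega^z(E)$ is a bounded solution. By \eqref{decay} it vanishes continuously on the part of the boundary outside $\bar E$.

We use the boundary Harnack inequality of Bauman \cite{Ba} in the following form. If $v,w$ are positive solutions in $B^+_{2r}(x_0)$ that vanish continuously on $B'_{2r}(x_0)$, then $\sup v/w\le N\inf v/w$, both taken over $B_r^+(x_0)$. Here $N$ depends only on $d$ and $K$. The consequences listed next are known (cf.\ \cite{Ba,FGMS}). We prove them in the form used above.

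\begin{lemma}\label{lem:app}
Let $B'=B'_r(x_0)$, let $E\subset B'$ be a Borel set, and put $q(z)=\omega^z(E)/\omega^z(B')$. There are $N$ and $\beta>0$, depending only on $d$ and $K$, such that

\textup{(i)} $\omega^z(\bR^{d-1}\setminus B')\le Ny/r$ for $z\in B^+_{r/2}(x_0)$, and $\omega^{(x_0,r)}(B')\ge1/N$;

\textup{(ii)} $\omega^{(x_0,r)}(E)\le Nq(z)$ for $z\notin B_{2r}(x_0)$;

\textup{(iii)} $q(z)\le(1+N(r/R)^\beta)\,q(z')$ for $R\ge2r$ and $z,z'\notin B_R(x_0)$.
\end{lemma}

\begin{proof}
Assertion (i) follows from \eqref{decay} and the Harnack inequality.

Put $G_t=\bR^d_+\setminus B_t(x_0)$. Let $v\ge0$ and $w>0$ be bounded solutions in the interior of $G_t$ that vanish continuously on the boundary points with $|x-x_0|>t$. The boundary and interior Harnack inequalities give $\sup v/w\le N\inf v/w$ on the hemisphere of radius $2t$. By the maximum principle for bounded functions, this inequality holds on all of $G_{2t}$.

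Apply this to $v(z)=\omega^z(E)$ and $w(z)=\omega^z(B')$, with $t=r$. For $z\in G_{2r}$ we get
$$
\omega^{(x_0,r)}(E)\le Nv(x_0,2r)\le Nq(x_0,2r)\le Nq(z),
$$
which is (ii).

Finally, let $m_i$ and $M_i$ be the infimum and supremum of $q$ on $G_{2^ir}$, $i\ge1$. We have shown that $M_1\le Nm_1$. Applying the same inequality to $v-m_iw$ and $w$ gives $M_{i+1}-m_i\le N(m_{i+1}-m_i)$. Hence
$$
M_{i+1}-m_{i+1}\le(1-1/N)(M_i-m_i),
$$
and (iii) follows by iteration.
\end{proof}

\end{document}
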